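# On the Gilbert–Pollak conjecture, in Banach planes and for weighted length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Gilbert–Pollak conjecture: the Steiner ratio of the Euclidean plane is $\sqrt3/2$. We also compute the Steiner ratio of every Banach plane with sixfold rotational symmetry, and we show that the Gilbert–Pollak inequality characterizes nonnegative curvature among complete surfaces.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Existence of extremal polygons. 4. Extremal polygons are equilateral. 5. The lower bound. 6. Application to weighted length. 7. The Steiner ratio of planes with sixfold symmetry.

## 1. Introduction

Given a finite subset $F$ of a Banach space $X$ and a positive weight $w$, the weighted Steiner problem asks for

$$
(\mathscr P)\qquad \operatorname{st}(F)=\inf\Big\{\int_C w\,d\mathscr H^1 : C\supseteq F \text{ compact and connected}\Big\}.
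$$

T. De Pauw, A. Lemenant and V. Millot [6] studied the existence and local regularity of minimizers. We take up the global question of how small the minimum can be. The natural competitor is a minimum spanning tree, which joins the points of $F$ to one another by geodesics and uses no other junction. Denote its length by $\operatorname{mst}(F)$. The *Steiner ratio* $\rho$ of the ambient space is the infimum of $\operatorname{st}(F)/\operatorname{mst}(F)$ over finite sets with at least two points.

In 1968 E.N. Gilbert and H.O. Pollak [10] conjectured that in the Euclidean plane, with $w\equiv1$, the equilateral triangle is the worst case:

$$
\operatorname{st}(F)\ \ge\ \frac{\sqrt3}{2}\,\operatorname{mst}(F)\qquad\text{for every finite } F. \tag{1}
$$

We prove this conjecture, Corollary 5.5.

D.-Z. Du and F.K. Hwang published an argument for (1) in 1992 [8]. It was later found to have a gap, and the problem was again recorded as open [12, 13]. Inequality (1) has been verified for up to eight points, see [19, 16]. For arbitrary $F$, the best constants we know of are $0.824$, due to F.R.K. Chung and R.L. Graham [5], and the recent computer assisted value $0.8559$ [15].

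Our method applies to every two dimensional Banach space. We show in Theorem 5.4 that

$$
\rho(X)\ \ge\ \kappa(X):=\min\big\{\|(1-t)a+tb\| : \|a\|=\|b\|=\|a-b\|=1,\ 0\le t\le1\big\}. \tag{2}
$$

Equality holds whenever the norm is invariant under a rotation of angle $\pi/3$, Theorem 7.2. It fails for some other norms: $\kappa(\ell_1^2)=1/2$, whereas $\rho(\ell_1^2)=2/3$ by [11]. Earlier work on normed planes includes [7, 9].

We also determine the smooth weights, defining a complete metric on the Euclidean plane, for which (1) remains true. They are those for which $\log w$ is superharmonic. More generally, (1) holds on a complete Riemannian surface if and only if its curvature is nonnegative, Theorem 6.3. The round sphere was treated in [20] on the basis of [8]. Covering spaces were studied in [14], and a curvature comparison for polygonal surfaces was obtained in [18].

We now describe the proof, starting with what it takes from Du and Hwang. Vary the edge lengths of a shortest tree while keeping their directions. The length of the tree varies linearly, and the distances between its leaves vary convexly. At an extremal configuration many of these distances must therefore be tied. If the tied segments lie in a polygon with $N$ vertices, a dimension count forces $2N-3$ of them, and they cut the polygon into equilateral triangles. Comparison with a hexagonal norm then concludes.

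The difficulty lies in the polygon. In [8] it is constructed from the tree. It must then behave well both when the tree degenerates and when the tree is cut into pieces, and this was not established.

We make two changes. First, the polygon becomes an independent unknown: an abstract flat disc, which may overlap itself when laid out in the plane. Second, the tree has to visit only a subset $S$ of the vertices. The other vertices move freely, and enter the problem through the bottleneck distance of 2.3. Cutting the tree now changes $S$ and leaves the polygon alone. Each free vertex adds two degrees of freedom and room for two more tied segments, so the count is unaffected. A polygon can collapse only into smaller polygons, and this gives compactness. Free vertices also allow us to unfold any planar configuration into a polygon, and to remove positive curvature.

## 2. Preliminaries

**2.1 (The ambient plane).** — Throughout, $X$ is a two dimensional Banach space. We fix an orientation and an auxiliary Euclidean norm $|\cdot|$, which is used to measure angles. Lengths refer to $\|\cdot\|$. The space is *rotund* if its unit circle contains no segment. It is *smooth* if each $u\neq0$ has exactly one *norming functional*, that is, one $f\in X^*$ with $\|f\|=1$ and $f(u)=\|u\|$.

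**2.2 (Networks).** — A *network* in a metric space is a finite tree whose nodes are placed at points of the space. Its length is the sum of the distances between adjacent nodes. It *spans* $F$ if each point of $F$ is a node. The least length of a network whose nodes are exactly the points of $F$ is $\operatorname{mst}(F)$.

Consider a geodesic space whose closed balls are compact. Pruning leaves and suppressing nodes of degree two outside $F$, we may restrict to networks with at most $2\operatorname{card}F$ nodes. Hence a shortest network spanning $F$ exists.

Its length is $\operatorname{st}(F)$, the least $\mathscr H^1$ measure of a compact connected set containing $F$. Indeed such a set, if of finite measure, is arcwise connected [2, 4.4.7]. Joining the points of $F$ one at a time, by arcs stopped when they meet the previous ones, produces a tree inside it.

We draw a shortest network with shortest paths as edges, and contract the edges of length zero. The result is an embedded tree, since otherwise part of a cycle could be deleted. Its leaves belong to $F$.

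**2.3 (The bottleneck distance).** — Let $(V,d)$ be a finite pseudometric space. Let $b(p,q)$ be the least $r$ such that $p$ and $q$ are joined by a chain in $V$ with steps at most $r$. Then $b\le d$, and $b$ satisfies the ultrametric inequality. It is the largest function with these two properties.

For nonempty $S\subseteq V$, let $\beta_V(S)$ be the length of a minimum spanning tree of $(S,b)$. This quantity is familiar from approximation algorithms, as the saving obtained by contracting $S$, see [21]. Let $c_S(r)$ be the number of classes of the equivalence relation $b\le r$ that meet $S$. The greedy algorithm for spanning trees gives

$$
\beta_V(S)=\int_0^\infty\big(c_S(r)-1\big)\,dr. \tag{3}
$$

We shall use three properties.

(A) $\beta_V(V)=\operatorname{mst}(V)$. Indeed the greedy algorithm for $d$ gives the same integral.

(B) If $S_1,\dots,S_m\subseteq V$ cover $S$ and their intersection graph is connected, then $\beta_V(S)\le\sum_i\beta_V(S_i)$. Indeed spanning trees of the $S_i$ together connect $\bigcup_iS_i$, and (3) is nondecreasing in $S$.

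(C) If $\phi:V'\to V$ is 1-Lipschitz, then $\beta_{V'}(S')\ge\beta_V(\phi(S'))$. Indeed $\phi$ maps chains to chains, so it does not increase bottleneck distances.

The next lemma is known, see [17, 7]. We include its proof.

**2.4 Lemma (Branch points).** — *Assume that:*

(A) *$X$ is smooth, and $u_1,\dots,u_m$ are unit vectors, $m\ge3$;*

(B) *the segments $[0,u_i]$ form a shortest network spanning the $u_i$, either in $X$ or in a closed half plane whose boundary contains $0$.*

*It follows that $m=3$, that the $u_i$ are pairwise linearly independent, and that they lie in no such half plane.*

*Proof.* There is a norm one projection onto any line through $0$. Using it on one side of the line gives a 1-Lipschitz retraction onto the other side. So in both cases the network is shortest in $X$.

Let $f_i$ be the norming functional of $u_i$. Moving the center shows that $\sum_if_i=0$. For $i\ne j$, attach the edges $i$ and $j$ to a new node $\varepsilon v$ joined to $0$. The length changes by $\varepsilon(\|v\|-(f_i+f_j)(v))+o(\varepsilon)$. Thus $\|f_i+f_j\|\le1$, whence $f_i(u_j)\le0$. Equality would make $f_i+f_j$ a second norming functional of $u_j$. Therefore

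$$f_i(u_j)<0\qquad(i\ne j).$$

For a partition of the indices into nonempty sets $I$ and $J$, the functional $\sum_If_i=-\sum_Jf_j$ is positive at $u_i$ for $i\in I$, and negative at $u_j$ for $j\in J$. Radon's theorem gives $m=3$.

The displayed inequalities exclude $u_i=\pm u_j$. They also prevent one of the vectors from being a positive combination of the other two. This proves the remaining assertions. ∎

## 3. Existence of extremal polygons

**3.1 (Standing hypotheses).** — In this section $X$ is rotund and smooth.

**3.2 (Polygons).** — Let $\Delta$ be a triangulation, by diagonals, of a convex $N$-gon with vertices $1,\dots,N$ in counterclockwise order. Let $z\in X^N$ satisfy

$$\det(z_j-z_i,z_k-z_i)\ge0\quad\text{for each triangle } i<j<k\text{ of }\Delta.$$

Take a separate copy of $\operatorname{conv}\{z_i,z_j,z_k\}$ for each triangle. For each diagonal $ij$, glue the two copies of $[z_i,z_j]$. We call the result $P=P(\Delta,z)$ a *polygon with $N$ vertices*. A segment counts as a polygon with two vertices. The natural map $\operatorname{dev}:P\to X$ need not be injective.

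The triangles are attached in the pattern of a tree, so the length metric of $P$ is

$$
d(x,y)=\min\sum_{l=0}^{m}\|\operatorname{dev}x_{l+1}-\operatorname{dev}x_l\|. \tag{4}
$$

Here $x_0=x$ and $x_{m+1}=y$, while $x_1,\dots,x_m$ range over the successive diagonals separating a triangle containing $x$ from one containing $y$. In particular $\operatorname{dev}$ is 1-Lipschitz, and the polygon cut off by a diagonal is isometrically contained in $P$. By the polygon cut off by a side we mean that side.

For a set $S$ of vertices, let $\operatorname{st}_P(S)$ be the least length of a network in $P$ spanning $S$. Put $\beta_P(S)=\beta_V(S)$, where $V$ is the set of *all* vertices of $P$, with the distance (4).

Fix $\Delta$ and describe points by barycentric coordinates. Replacing $z$ by $z'$ changes (4) by at most $2N\max_i\|z_i-z_i'\|$. Hence $\operatorname{st}_P(S)$ and $\beta_P(S)$ are continuous in $z$, including where triangles degenerate.

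We call $P$ *proper* if none of its triangles is degenerate. It is then a closed disc with all its vertices on the boundary. Near any other point, $\operatorname{dev}$ is an isometry onto a relatively open subset of $X$ or of a closed half plane. By rotundity, shortest paths are straight except at vertices.

**3.3 (Flips).** — Consider two adjacent triangles $pqr$ and $pqr'$. A *flip* replaces the diagonal $pq$ by $rr'$ and keeps $z$. We allow it in three cases:

(i) the two triangles form a strictly convex quadrilateral;

(ii) $z_r$ lies strictly between $z_p$ and $z_q$, and $pqr'$ is nondegenerate;

(iii) both $z_r$ and $z_{r'}$ lie strictly between $z_p$ and $z_q$.

In each case the orientation condition is preserved. Both before and after the flip, the two triangles glue to the convex set $\operatorname{conv}\{z_p,z_q,z_r,z_{r'}\}$. A flip therefore changes neither the metric space $P$ nor its vertices.

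**3.4 (Irreducible pairs).** — Let $\rho_N$ be the infimum of $\operatorname{st}_P(S)/\beta_P(S)$, over polygons with at most $N$ vertices and sets $S$ of vertices with $\beta_P(S)>0$. Then $1=\rho_2\ge\rho_3\ge\cdots$. If $P$ has $N\ge3$ vertices, we call the pair $(P,S)$ *irreducible* when

$$\operatorname{st}_P(S)<\rho_{N-1}\,\beta_P(S).$$

This forces $\beta_P(S)>0$, and hence $\operatorname{st}_P(S)>0$.

**3.5 Lemma.** — *Assume that:*

(A) *$P$ is a polygon with $N$ vertices, and $S$ is a set of vertices of $P$;*

(B) *$P_1,\dots,P_m$ are polygons with fewer than $N$ vertices, isometrically contained in $P$, whose vertices are vertices of $P$;*

(C) *$P'$ is obtained from their disjoint union by attaching each $P_j$ to $P_{j+1}$ at a common vertex;*

(D) *some 1-Lipschitz map $P\to P'$ sends each point of $S$ to itself, regarded as a vertex of one of the $P_j$.*

*It follows that $(P,S)$ is not irreducible.*

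*Proof.* Map a shortest network for $S$ into $P'$. Subdivide its edges where they pass through attaching points, and cut it at every node placed at an attaching point. Each piece $T_\alpha$ lies in a single $P_j$. Let $S_\alpha$ be the set of its nodes that are vertices of $P_j$. By 2.3(C),

$$\operatorname{length}T_\alpha\ \ge\ \rho_{N-1}\beta_{P_j}(S_\alpha)\ \ge\ \rho_{N-1}\beta_P(S_\alpha).$$

Sum over $\alpha$ and apply 2.3(B). ∎

**3.6 Proposition.** — *Let $(P,S)$ be irreducible, $P=P(\Delta,z)$. The following hold.*

(A) *A sequence of flips makes $P$ proper.*

(B) *Every $z_i$ belongs to $\operatorname{conv}\{z_p:p\in S\}$.*

*Proof.* (A) Among the triangulations reachable by flips, choose one with the fewest degenerate triangles and, subject to this, the least total edge length.

No edge has length zero. If a diagonal did, $P$ would consist of two smaller polygons attached at a vertex. If a side did, its triangle would be a segment, and collapsing that triangle would present $P$ as a polygon with $N-1$ vertices. Both contradict 3.5.

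Suppose there is a degenerate triangle. Choose one, $pqr$, whose longest edge $pq$ is as long as possible. Then $z_r$ lies strictly between $z_p$ and $z_q$. If $pq$ is a side, $P$ consists of the polygons cut off by $pr$ and $rq$, attached at $r$. This contradicts 3.5.

Thus $pq$ borders a second triangle $pqr'$. If that triangle is nondegenerate, flip (ii) lowers the number of degenerate triangles. If it is degenerate, then $pq$ is its longest edge, by our choice. Flip (iii) then keeps the number of degenerate triangles and lowers the total edge length. Both are impossible.

(B) We may assume $P$ is proper. Let $v$ be a vertex such that $z_v$ is an extreme point of $\operatorname{conv}\{z_1,\dots,z_N\}$. The angle of $P$ at $v$ is less than $\pi$, since otherwise $\operatorname{dev}P$ would contain a segment centered at $z_v$. It suffices to show that $v\in S$. Suppose not.

Perform flips of type (i) on diagonals issuing from $v$ as long as possible. Each lowers the degree of $v$ and keeps $P$ proper. At the end, let $q_0,\dots,q_m$ be the neighbors of $v$ in order. Let $\Phi$ be the union of the triangles at $v$, and let $\Gamma$ be the broken line $q_0\cdots q_m$.

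The angles of $\Phi$ at $q_1,\dots,q_{m-1}$ are at least $\pi$. Taking $z_v$ as origin, we can therefore identify $\Phi$ with the subset $\{\psi\le1\}$ of a convex sector, where $\psi$ is concave and positively homogeneous and $\Gamma=\{\psi=1\}$.

A shortest path in $\Phi$ from $q_0$ to $q_m$ avoids the convex corner $v$, so it consists of segments with endpoints on $\Gamma$. On such a segment $\psi\ge1$, so the segment lies in $\Gamma$. Hence $\Gamma$ is a shortest path in $\Phi$.

Send $x\in\Phi$ to the point of $\Gamma$ at arclength $\min\{d(q_0,x),\operatorname{length}\Gamma\}$ from $q_0$. This is a 1-Lipschitz retraction of $\Phi$ onto $\Gamma$. Extend it by the identity on the polygons $P_j$ cut off by the edges $q_{j-1}q_j$. These polygons omit $v$ and contain every other vertex. So 3.5 applies, a contradiction. ∎

We call $(P,S)$ *extremal* if $P$ has $N$ vertices and $\operatorname{st}_P(S)=\rho_N\beta_P(S)>0$. We also put

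$$Q(z)=\sum_{i<j}|z_i-z_j|^2.$$

**3.7 Theorem (Existence).** — *If $\rho_N<\rho_{N-1}$, there is an extremal pair $(P,S)$ such that:*

(A) *$P$ is proper and $\operatorname{st}_P(S)=1$;*

(B) *$\operatorname{card}S$ is least among extremal pairs;*

(C) *$Q$ is greatest among extremal pairs with this value of $\operatorname{card}S$ and with $\operatorname{st}_P(S)=1$.*

*Proof.* Fix $\rho_N<c<\rho_{N-1}$. Consider all triples $(\Delta,z,S)$ as in 3.2 for which

$$\sum_iz_i=0,\qquad \operatorname{st}_P(S)=1,\qquad \beta_P(S)\ge1/c.$$

By scaling and translation, such triples exist. There are finitely many choices of $\Delta$ and $S$, and for each choice the admissible $z$ form a closed set. All these pairs are irreducible, and $\|z_p-z_q\|\le\operatorname{st}_P(S)=1$ for $p,q\in S$. By 3.6(B) the set of triples is bounded, hence compact.

On it, maximize $\beta_P(S)$, then minimize $\operatorname{card}S$, then maximize $Q$. Finally apply 3.6(A), which changes none of these quantities. ∎

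## 4. Extremal polygons are equilateral

**4.1 (Standing hypotheses).** — In this section $X$ is rotund and smooth, $\rho_N<\rho_{N-1}$, and $(P,S)$ is given by 3.7. We let $T$ be a shortest network spanning $S$, drawn as in 2.2, and $n=\operatorname{card}S$. Since $b\le d$ and $\rho_N<1$, we have $n\ge3$.

**4.2 Lemma.** — *The leaves of $T$ are the points of $S$, and the rest of $T$ lies in the interior of $P$. The tree consists of $2n-3$ straight edges, which meet in threes with pairwise independent directions.*

*Proof.* Cut $T$ at every vertex of $P$ that it contains other than as a leaf. Call the pieces $T_\alpha$, and their sets of leaves $S_\alpha$. By 2.3(B),

$$
1=\rho_N\beta_P(S)\le\sum_\alpha\rho_N\beta_P(S_\alpha)\le\sum_\alpha\operatorname{st}_P(S_\alpha)\le\sum_\alpha\operatorname{length}T_\alpha=1.
$$

So each $(P,S_\alpha)$ is extremal, and $\operatorname{card}S_\alpha\ge n$ by 3.7(B). If there were several pieces, two of them would each contain only one cut point. Then $T$ would have at least $2(n-1)>n$ leaves, which is impossible. Hence the only vertices of $P$ on $T$ are its leaves, and these form $S$.

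Apply 2.4 to a small star around each branch point. It shows that branch points are interior to $P$ and have degree three, with pairwise independent directions. So there are $2n-3$ edges.

Each edge is a shortest path passing through no vertex, hence is straight. If it touched the boundary at a point other than a vertex, it would lie along a side. This is excluded because one of its ends is a branch point. ∎

We call a pair of distinct vertices $p,q$ *tight* if $d(p,q)=b(p,q)$.

**4.3 Lemma.** — *Each tight pair is joined by a straight shortest path through no other vertex. These chords meet only at their endpoints. In particular there are at most $2N-3$ tight pairs.*

*Proof.* If a shortest path from $p$ to $q$ passes through another vertex $r$, then

$$b(p,q)\le\max\{d(p,r),d(r,q)\}<d(p,q).$$

This proves the first assertion. For consecutive vertices we take the side as the chord.

Suppose two distinct chords $pq$ and $p'q'$ meet at a point $x$ that is not a vertex. They cross transversally, since otherwise they would coincide. Name the endpoints so that $p$ is the closest to $x$. The path from $p$ to $p'$ through $x$ has a corner, so

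$$d(p,p')<d(p,x)+d(x,p')\le d(q',x)+d(x,p')=d(p',q').$$

Likewise $d(p,q')<d(p',q')$. Thus $b(p',q')<d(p',q')$, a contradiction.

Since $P$ is a disc with its vertices on the boundary, the tight pairs form a family of sides and noncrossing diagonals of an $N$-gon. Such a family has at most $2N-3$ members, with equality only for a triangulation. ∎

**4.4 Theorem (Equilateral structure).** — *There is $h>0$ such that:*

(A) *$\beta_P(S)=(n-1)h$;*

(B) *the chords of 4.3 cut $P$ into flat triangles, all of whose edges have length $h$.*

*Proof.* Let $h_1<\dots<h_k$ be the positive values of $b$, and let $E$ be the number of tight pairs. Each $h_j$ is the distance of some tight pair, because two classes of the relation $b\le r$ merge at $r=h_j$. For a tight pair we have $d(p,q)=\|z_p-z_q\|$, by 4.3. We let $f_{pq}$ be the norming functional of $z_p-z_q$.

Root $T$ at a leaf. Its edges $e$ develop onto vectors $\ell_eu_e$, with $\ell_e>0$ and $\|u_e\|=1$. Introduce the unknowns

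$$\dot\ell_e\in\mathbb R\ \ (e\text{ an edge of }T),\qquad \dot z_v\in X\ \ (v\notin S),\qquad \dot h_1,\dots,\dot h_k\in\mathbb R.$$

They form a space of dimension $(2n-3)+2(N-n)+k=2N-3+k$. For a node $\nu$ of $T$, put $\dot z_\nu=\sum\dot\ell_eu_e$, the sum being taken along the path from the root to $\nu$. In particular $\dot z_p$ is now defined for every vertex $p$ of $P$. Impose the $E+1$ linear equations

$$
\sum_e\dot\ell_e=0,\qquad f_{pq}(\dot z_p-\dot z_q)=\dot h_j\quad\text{for each tight pair with } d(p,q)=h_j. \tag{5}
$$

Fix a solution. For small $|t|$, the polygon $P_t=P(\Delta,z+t\dot z)$ is proper. Let $d_t$ be its metric.

*Claim 1. For small $|t|$, $\operatorname{st}_{P_t}(S)\le1$.*

In the plane, move the developed position of each node $\nu$ by $t\dot z_\nu$. The edges keep their directions, and their total length is $\sum_e(\ell_e+t\dot\ell_e)=1$. We check that the moved tree lifts to $P_t$.

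By 4.2, we can subdivide $T$ into finitely many segments of two kinds. A segment of the first kind lies in a disc compactly contained in the interior of one triangle, or of the union of two adjacent triangles. A segment of the second kind joins a leaf $p$ to an interior point of a triangle at $p$, or of a diagonal issuing from $p$. Move the subdivision points proportionally along their edges.

The map $\operatorname{dev}$ is injective on the union of two adjacent triangles. So for small $|t|$, each moved point other than a leaf has a unique lift to the one or two triangles that contained it. A segment of the first kind stays in its disc. A segment of the second kind still has both ends in a single triangle at $p$. Thus every segment lifts, and the claim follows.

*Claim 2. There is $\dot\beta\in\mathbb R$ such that $\beta_{P_t}(S)\ge\beta_P(S)+t\dot\beta$ for small $|t|$.*

Define $b^t$ by replacing each value $h_j$ of $b$ with $h_j+t\dot h_j$. For small $|t|$ these values are positive and in the same order, so $b^t$ is an ultrametric. If $p\neq q$ is not a tight pair, then $b^t(p,q)<d_t(p,q)$ by continuity. If it is tight, then by (5)

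$$d_t(p,q)\ \ge\ \|z_p-z_q+t(\dot z_p-\dot z_q)\|\ \ge\ h_j+t\dot h_j=b^t(p,q).$$

Hence $b^t$ is at most the bottleneck distance of $P_t$. By (3), the length of a minimum spanning tree of $(S,b^t)$ is an affine function of $t$. This proves the claim.

*Claim 3. The only solution of (5) is zero.*

By the definition of $\rho_N$ and the first two claims,

$$1+t\rho_N\dot\beta\ \le\ \rho_N\beta_{P_t}(S)\ \le\ \operatorname{st}_{P_t}(S)\ \le\ 1$$

for both signs of $t$. So $\dot\beta=0$ and equality holds throughout. Each $(P_t,S)$ is therefore extremal, and 3.7(C) gives $Q(z+t\dot z)\le Q(z)$. Since

$$Q(z+t\dot z)+Q(z-t\dot z)=2Q(z)+2t^2Q(\dot z),$$

we obtain $Q(\dot z)=0$. The root is fixed, so $\dot z_p=0$ for every vertex $p$. By (5), all the $\dot h_j$ vanish.

Each branch point has two children, to which it is joined in independent directions. If both children are fixed, so is the branch point. Working from the leaves towards the root, we find that all nodes are fixed. So all the $\dot\ell_e$ vanish, and the claim is proved.

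Claim 3 gives $E+1\ge2N-3+k$, whereas $E\le2N-3$ by 4.3. Thus $k=1$ and $E=2N-3$. The first equality is (A), with $h=h_1$.

By the second, the chords cut $P$ into $N-2$ discs, each bounded by three chords of length $h$. The map $\operatorname{dev}$ sends the boundary of such a disc bijectively onto the boundary of an equilateral triangle of $X$. In the interior it is an orientation preserving local homeomorphism. Counting degrees, we see that it maps the disc homeomorphically onto the triangle. This is (B). ∎

## 5. The lower bound

**5.1 (Standing hypotheses).** — In 5.2 and 5.3, $X$ is rotund and smooth. In 5.4 it is arbitrary.

The next proof compares $\|\cdot\|$ with a hexagonal norm, as in [8]. We carry out the comparison with barycentric coordinates, in the manner of the simplex embeddings of [4].

**5.2 Proposition.** — *For every $N$ one has $\rho_N\ge\kappa(X)$.*

*Proof.* We have $\rho_2=1\ge\kappa(X)$. By induction we may assume $\rho_N<\rho_{N-1}$. Let $P,S,T,n,h$ be as in Section 4.

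For each vertex $p$, let $\lambda_p$ be the function on $P$ which is affine on each triangle of 4.4(B), equals $1$ at $p$, and vanishes at the other vertices. Consider a displacement $v$ within one triangle. The three increments $\delta\lambda_p$ have sum zero. Put $\sigma=\sum_p(\delta\lambda_p)^+$. For a suitable naming $p,q,r$ of the vertices and some $t\in[0,1]$,

$$v=\pm\sigma\big((1-t)(z_p-z_q)+t(z_p-z_r)\big).$$

The triangle is equilateral, so

$$
\|v\|\ \ge\ \kappa(X)\,h\sum_p(\delta\lambda_p)^+. \tag{6}
$$

Orient $T$ away from one of its leaves. For each of the other $n-1$ leaves $p$, the function $\lambda_p$ goes from $0$ to $1$ along the path from the root to $p$. Summing (6) over $T$ gives

$$\operatorname{st}_P(S)\ \ge\ \kappa(X)\,h\,(n-1)=\kappa(X)\,\beta_P(S).$$

Since $(P,S)$ is extremal, $\rho_N\ge\kappa(X)$. ∎

**5.3 Proposition (Unfolding).** — *Assume that one of the following holds:*

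(A) *$Y$ is a convex subset of $X$, triangulated by finitely many nondegenerate triangles;*

(B) *$X$ is Euclidean, and $Y$ is a closed connected surface obtained by gluing finitely many nondegenerate triangles isometrically along their edges.*

*Give $Y$ its length metric and let $V$ be its set of vertices. It follows that $\operatorname{st}_Y(S)\ge\kappa(X)\beta_V(S)$ for every nonempty $S\subseteq V$.*

*Proof.* A shortest network spanning $S$ consists of finitely many straight segments. Cut it at the points of $V$. By 2.3(B), it suffices to treat a tree $T$ which meets $V$ exactly in its set of leaves $S$.

The space $Y\setminus V$ deformation retracts onto the dual graph of the triangulation. Its universal cover is therefore tiled by copies of the triangles, deprived of their vertices, attached in the pattern of a tree.

The set $T\setminus S$ is simply connected, so it lifts to this cover. The lift meets finitely many tiles, because near each leaf it runs within a single triangle. These tiles form a subtree of the pattern. Restore their vertices, and lay them out in $X$ one after the other, with adjacent tiles on opposite sides of their common edge. In case (A) we simply use their positions in $Y$.

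We obtain a proper polygon $P$ and a 1-Lipschitz map $P\to Y$ sending vertices into $V$. The polygon contains a copy of $T$ whose leaves form a set $\tilde S$ of vertices lying over $S$. By 5.2 and 2.3(C),

$$\operatorname{length}T\ \ge\ \kappa(X)\,\beta_P(\tilde S)\ \ge\ \kappa(X)\,\beta_V(S).\qquad∎$$

**5.4 Theorem (Lower bound).** — *Assume that:*

(A) *$X$ is a two dimensional Banach space and $F\subseteq X$ is finite and nonempty;*

(B) *$C\subseteq X$ is compact, connected and contains $F$.*

*It follows that $\mathscr H^1(C)\ge\kappa(X)\operatorname{mst}(F)$.*

*Proof.* By 2.2, it suffices to bound the length of a shortest network.

Suppose first that $X$ is rotund and smooth. By 2.4, a branch point outside $F$ is not an extreme point of the convex hull of the network. So the network lies in $Y=\operatorname{conv}F$. If $Y$ is a segment, then $\operatorname{st}(F)=\operatorname{mst}(F)$. Otherwise triangulate $Y$ with vertex set $F$, apply 5.3 with $S=V=F$, and use 2.3(A).

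In general, approximate the norm by rotund smooth norms, giving spaces $X_j$. Both $\operatorname{st}(F)$ and $\operatorname{mst}(F)$ converge. Taking limits of minimizers in (2) shows that $\liminf_j\kappa(X_j)\ge\kappa(X)$. ∎

**5.5 Corollary (The Gilbert–Pollak conjecture).** — *The Steiner ratio of the Euclidean plane is $\sqrt3/2$.*

*Proof.* Here $\kappa(X)$ is the height $\sqrt3/2$ of a unit equilateral triangle. The vertices of that triangle have $\operatorname{mst}=2$, and they are joined to its center by a network of length $\sqrt3$. ∎

## 6. Application to weighted length

**6.1 (Two facts about surfaces).** — In this section $X$ is Euclidean, and Riemannian surfaces are connected and without boundary. We use two classical results.

(A) Let $Y$ be a closed surface with a flat metric having finitely many cone points, and let $V$ be a finite nonempty set containing them. Then $Y$ has a triangulation as in 5.3(B) with vertex set $V$, see [3, Section 2].

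(B) Let $M$ be a complete simply connected surface of nonnegative curvature. The mutual distances of any finite family of points of $M$ can be approximated arbitrarily well by the intrinsic distances of a family of points on the boundary of a convex polytope in $\mathbb R^3$. This follows from Alexandrov's theorems on realization by convex surfaces and on the convergence of their metrics [1].

**6.2 Proposition.** — *Inequality (1) holds on the boundary $M$ of a convex polytope in $\mathbb R^3$, with its intrinsic metric.*

*Proof.* We remove the curvature by cutting and inserting triangles, a device that goes back to [1].

Let $T$ be a shortest network spanning $F$. Cut it at the points of $F$. Each piece is shortest for its own leaves, and spanning trees of these sets of leaves together connect $F$. So we may assume that $F$ is the set of leaves of $T$.

The total angle at a cone point of $M$ is less than $2\pi$, so no shortest path passes through one. At a branch point of $T$, consecutive edges make an angle of at least $2\pi/3$, since otherwise $T$ could be shortened. Hence branch points are not cone points, and their three angles equal $2\pi/3$.

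Cut $M$ open along $T$. This gives a disc $D$ whose boundary angles are at most $\pi$, except at the points of $F$. For each cone point $c\notin F$, choose a shortest path $\gamma_c$ in $D$ from $c$ to the set $F$. It passes through no other cone point. It does not touch $\partial D\setminus F$, where $D$ is locally convex. It is therefore straight, and it meets $T$ only at its end.

Two of these paths can meet only at their ends. Indeed, exchanging their final portions at a transversal crossing would produce a shortest path with a corner. If they overlapped, one would contain the starting point of the other.

Now slit $M$ along each $\gamma_c$, separating the sectors into which the slits divide a neighborhood of each point of $F$. Into each slit insert two adjacent isosceles triangles with apex $c$ and legs of the same length as $\gamma_c$. Choose their apex angles equal, and such that the total angle at $c$ becomes $2\pi$. Their bases remain free. We obtain a compact surface $M'$. Mark the copies of the points of $F$ and the base vertices of the inserted triangles. Away from the marked points, $M'$ is flat and its boundary is straight.

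Map each point of an inserted triangle to the point of $\gamma_c$ at the same distance from $c$, measured along $\gamma_c$. Elsewhere use the identity. This defines a 1-Lipschitz map $M'\to M$ that sends marked points into $F$. The tree $T$ survives in $M'$, and its leaves form a set $S$ of marked points lying over $F$.

Let $Y$ be the double of $M'$, or $M'$ itself if there was no slit, and let $V$ be its set of marked points. Composing with the folding map gives a 1-Lipschitz map $V\to F$. By 6.1(A), 5.3, 2.3(C) and 2.3(A),

$$\operatorname{length}T\ \ge\ \tfrac{\sqrt3}{2}\,\beta_V(S)\ \ge\ \tfrac{\sqrt3}{2}\,\beta_F(F)=\tfrac{\sqrt3}{2}\operatorname{mst}(F).\qquad∎$$

**6.3 Theorem.** — *For a complete Riemannian surface $M$, the following are equivalent:*

(A) *the Gauss curvature of $M$ is nonnegative;*

(B) *inequality (1) holds in $M$.*

*When they hold, $\rho(M)=\sqrt3/2$.*

*Proof.* Assume (A). A network spanning $F$ lifts to the universal cover with the same length, and the lifted points of $F$ are no closer to one another. So we may assume $M$ is simply connected. Apply 6.1(B) to the nodes of the network, use 6.2, and pass to the limit.

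For the converse, take three geodesics of small length $r$ issuing from a point $x$ at angles $2\pi/3$. Let $F$ consist of their ends, so that $\operatorname{st}(F)\le3r$. If the curvature at $x$ is negative, Rauch comparison shows that the distances in $F$ exceed $\sqrt3\,r$, and (1) fails.

In any case these distances are $\sqrt3\,r+o(r)$, which gives $\rho(M)\le\sqrt3/2$. ∎

**6.4 Corollary.** — *Let $w:\mathbb R^2\to(0,\infty)$ be smooth and such that the metric $w\,|dx|$ is complete. Then problem $(\mathscr P)$ satisfies (1), with $\operatorname{mst}$ computed in this metric, if and only if $\log w$ is superharmonic.*

*Proof.* The curvature of this metric is $-w^{-2}(\partial_1^2+\partial_2^2)\log w$. ∎

## 7. The Steiner ratio of planes with sixfold symmetry

**7.1 (Standing hypotheses).** — In this section $X=\mathbb C$, $\zeta=e^{i\pi/3}$, and $\|\zeta x\|=\|x\|$ for all $x$. The norm need not be rotund or smooth.

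**7.2 Theorem (Exact value).** — *One has*

$$
\rho(X)=\kappa(X)=\min\big\{\|(1-t)a+t\zeta a\| : \|a\|=1,\ 0\le t\le1\big\}. \tag{7}
$$

*Proof.* Call the right hand side $\kappa'$. Since $\|a-\zeta a\|=\|a\|$, we have $\kappa(X)\le\kappa'$. For the reverse inequality, we show that the only unit vectors $b$ with $\|a-b\|=1$ are $\zeta^{\pm1}a$.

Such a $b$ is the end of a chord of the unit circle which is parallel to $a$ and has length one. The length of the section of the unit ball by a line parallel to $a$ is a concave function of the height of the line, and it equals $2$ at the center. So on each side of $\mathbb Ra$ the chord is unique, unless the unit circle contains a segment parallel to $a$ of length greater than one.

Such a segment, or its opposite, would contain $[\zeta a,\zeta^2a]$. By symmetry the unit circle would then be the hexagon with vertices $\zeta^ka$, whose sides have length exactly one. This is a contradiction. Thus $\kappa(X)=\kappa'$, and $\rho(X)\ge\kappa'$ by 5.4.

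It remains to prove that $\rho(X)\le\mu:=\|sa+t\zeta a\|$ whenever $\|a\|=1$, $s,t>0$ and $s+t=1$. Reflecting the plane together with its norm if necessary, we assume $s\ge t$.

Tile the plane by the triangles of the lattice $a(\mathbb Z+\zeta\mathbb Z)$. Distinct lattice points are at distance at least one. Indeed, up to rotation their difference is $(p+q\zeta)a$ with integers $p,q\ge0$. Subtracting it from $(p+q)a$ and from $(p+q)\zeta a$ shows that its norm is at least $\max\{p,q\}$.

Consider a tile with counterclockwise vertices $A_1,A_2,A_3$ and barycentric coordinates $\lambda_i$, indices being taken modulo 3. Put

$$u_i=A_i-sA_{i+1}-tA_{i+2},\qquad L_i=\{t\lambda_{i+1}=s\lambda_{i+2}\}.$$

Then $\|u_i\|=\mu$, and $L_i$ is the line through $A_i$ parallel to $u_i$. Along $u_i$, the coordinates $(\lambda_i,\lambda_{i+1},\lambda_{i+2})$ change at the rates $(1,-s,-t)$.

Follow a ray of direction $u_i$ from an interior point not on $L_i$. We say that it *heads for* $A_i$. The next tile can be labelled counterclockwise so that the ray has direction $-u_1$ there. There are two possibilities.

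- If $t\lambda_{i+1}>s\lambda_{i+2}$, the ray leaves through the side opposite $A_{i+2}$. In the new labels it enters through $A_1A_2$, and the vertex it headed for is $A_2$. Call this an entry of *type I*.
- If $t\lambda_{i+1}<s\lambda_{i+2}$, it leaves through the side opposite $A_{i+1}$. In the new labels it enters through $A_3A_1$, and the vertex it headed for is $A_3$. Call this an entry of *type II*.

We grow a tree tile by tile. In each tile, its trunk runs in the direction $-u_1$ until it meets $L_j$, for a choice of $j\in\{2,3\}$. There a branch goes off to $A_j$, and the trunk continues in the direction $u_k$, where $\{j,k\}=\{2,3\}$. We speak of a left or right turn according as the entry and exit sides share the vertex on the left or on the right. The choice of $j$ is made as follows.

*Type I.* The trunk meets $L_2$, and we take $j=2$. At that point $\lambda_1\le\lambda_3<\lambda_2$, so $t\lambda_1<s\lambda_2$. We turn right, and the next entry has type II.

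*Type II.* The trunk meets $L_3$ at a point $x$.

- If $t\lambda_3>s\lambda_1$ at $x$, take $j=3$. We turn left, and the next entry has type I.
- If $t\lambda_3<s\lambda_1$ at $x$, there are two options. Taking $j=3$ gives a right turn. Alternatively the trunk goes on to meet $L_2$, where $t\lambda_1<s\lambda_2$, and taking $j=2$ gives a left turn. With either option the next entry has type II.

For a given sequence of choices, each entry point is an injective affine function of the first one. By avoiding countably many starting points, we can therefore ensure that equality never occurs at $x$.

Start with an entry of type II. The sequence of turns is made of blocks "left, right" and of single turns that we are free to choose. Choose these alternately right and left, beginning with right. The number of left turns minus the number of right turns then stays in $\{-1,0,1\}$, so it vanishes after every second turn. Thus every second side crossed is parallel to the first, and is crossed in the same sense. The tiles form a stack of rhombi, one in each row of the lattice. In particular the first $m$ tiles have $m+2$ distinct vertices.

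When the trunk enters a tile, neither $A_2$ nor $A_3$ has been reached: one is new, and the trunk was heading for the other. So the part $T_m$ of the tree within the first $m$ tiles reaches a set $F_m$ of $m$ distinct lattice points, and $\operatorname{mst}(F_m)\ge m-1$.

Orient $T_m$ away from its starting point. The length of each segment is $\mu$ times the sum of the positive increments of the barycentric coordinates. The coordinate of a given vertex increases along a single path, namely the trunk while the vertex is waiting, followed by the branch to that vertex. It increases nowhere else, so it contributes at most $1$. Therefore

$$\operatorname{st}(F_m)\le\operatorname{length}T_m\le\mu\,(m+2).$$

Letting $m\to\infty$ gives $\rho(X)\le\mu$. ∎

**7.3 Corollary.** — *Under the hypotheses 7.1, $\rho(X)\le\sqrt3/2$, with equality if and only if $X$ is Euclidean.*

*Proof.* The points of $[a,\zeta a]$ are $\frac{\sqrt3}{2\cos\delta}e^{i(\pi/6+\delta)}a$, with $|\delta|\le\pi/6$. If $\rho(X)\ge\sqrt3/2$, then (7) gives $\|e^{i(\pi/6+\delta)}a\|\ge\|a\|\cos\delta$ for every $a$. Apply this $2m$ times with $\delta=\theta/(2m)$, and let $m\to\infty$. We obtain $\|e^{i\theta}a\|\ge\|a\|$ for all $\theta$ and $a$, so the norm is Euclidean. Corollary 5.5 completes the proof. ∎
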